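\documentclass{amsart}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\UU}{\mathrm{U}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}

\begin{document}

\title[Groups of invertible elements]
      {Isomorphisms between groups of invertible elements of $C^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 46L05; Secondary 22E65, 46H40}

\begin{abstract}
We prove that an abstract isomorphism between the general linear groups, or between the unitary groups, of two infinite-dimensional primitive unital $C^*$-algebras comes, up to a scalar factor, from an isomorphism or anti-isomorphism of the algebras. This extends Dye's theorem from factors to simple $C^*$-algebras.
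\end{abstract}

\maketitle

\section{Introduction} \label{section1}

How much of an algebra can be recovered from its multiplication is an old question. Milgram \cite{Milgram} showed that a compact space is determined by the multiplicative semigroup of its real continuous functions. Mr\v{c}un and \v{S}emrl \cite{MS} proved that, for $C^r$-functions on manifolds, every isomorphism of such semigroups is even linear. For a unital $C^*$-algebra $A$ one may keep still less, namely the group $\GL(A)$ of invertible elements or the unitary group $\UU(A)$, with no topology. In the commutative case too little then remains. For example, let $X$ be any contractible compact metric space with more than one point. Then $\GL(C(X))$ is the product of $\CC^\times$ and a rational vector space of dimension continuum.

At the opposite extreme, Dye \cite{Dye} proved in 1955 that an isomorphism between the unitary groups of two factors, not of type $\mathrm{I}_{2n}$, agrees up to a character with a linear or conjugate-linear $*$-isomorphism. Sakai \cite{Sakai} treated uniformly continuous isomorphisms for $AW^*$-factors. The corresponding question for simple $C^*$-algebras was taken up by Al-Rawashdeh, Booth and Giordano \cite{ABG} for unitary groups, and by Giordano and Sierakowski \cite{GS} for general linear groups. Using the classification theorems, they showed that the abstract group is a complete invariant for unital Kirchberg algebras in the UCT class. They also showed that the \emph{topological} group is a complete invariant for simple unital AH-algebras of real rank zero and slow dimension growth. Chand and Robert \cite{CR} established automatic continuity for special unitary groups under regularity assumptions. They deduced a Dye-type theorem for separable prime algebras which have no tracial states and contain full square-zero elements. In ring theory there are results for $\GL_n$ over general rings, such as \cite{Zelmanov}, but these depend on matrix units. As far as we know, the question has remained open for arbitrary simple algebras, for both groups.

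In this note we answer it for all primitive algebras, that is, for those with a faithful irreducible representation. They include all simple and all separable prime $C^*$-algebras.

\begin{theorem} \label{theorem1}
Let $A$ and $B$ be infinite-dimensional primitive unital $C^*$-algebras.
\begin{enumerate}
\item [(i)] Let $\Phi\colon G_A\to G_B$ be an abstract group isomorphism between open subgroups of $\GL(A)$ and $\GL(B)$. Then there are a homomorphism $\chi\colon G_A\to\CC^\times$ and a linear or conjugate-linear bijection $\psi\colon A\to B$ such that either $\psi$ is multiplicative and
\[ \Phi(g)=\chi(g)\psi(g) \qquad (g\in G_A), \]
or $\psi$ is anti-multiplicative and
\[ \Phi(g)=\chi(g)\psi(g)^{-1} \qquad (g\in G_A). \]
\item [(ii)] Let $\Phi\colon G_A\to G_B$ be an abstract group isomorphism between open subgroups of $\UU(A)$ and $\UU(B)$. Then there are a homomorphism $\chi\colon G_A\to\TT$ and a linear or conjugate-linear $*$-isomorphism $\psi\colon A\to B$ such that
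\[ \Phi(u)=\chi(u)\psi(u) \qquad (u\in G_A). \]
\end{enumerate}
\end{theorem}

\begin{corollary} \label{corollary2}
For $A$ and $B$ as above, the following are equivalent:
\begin{enumerate}
\item [(i)] $\GL(A)$ and $\GL(B)$ are isomorphic as abstract groups;
\item [(ii)] $\UU(A)$ and $\UU(B)$ are isomorphic as abstract groups;
\item [(iii)] $A$ is $*$-isomorphic to $B$ or to its opposite algebra.
\end{enumerate}
\end{corollary}

The algebras are not assumed to be separable or nuclear, to have projections, or to satisfy any regularity condition. Part (i) of the theorem fails for matrix algebras, because of the discontinuous automorphisms of the field $\CC$. The factor $\chi$ cannot be omitted and need not be continuous. Indeed, for the unitized compact operators $\CC^\times$ is a direct factor of $\GL(A)$, and any automorphism may be applied to it.

The difficulty is to prove that $\Phi$ is continuous modulo scalars. For part (i) we start from the idea of \cite[Lemma 6]{MS}. If the map were unbounded on each of infinitely many disjoint pieces, then small elements from all the pieces could be added up to a single element which can have no image. Such arguments go back in Banach algebra theory to Kaplansky \cite{Kaplansky} and to Bade and Curtis \cite{BC}. Here the pieces are additive groups of square-zero elements, and nested local units take the place of cut-off functions. We then detect the distance to the scalars by commutator identities, in the spirit of van der Waerden \cite{vdW}. The extraction of elementary matrices by repeated commutators is classical \cite{Bass}, and the use of matrix cones generated by square-zero elements follows \cite{Robert,CR}. Once continuity is known, we pass to Lie algebras and apply a theorem of Bre\v{s}ar \cite{Bresar}.

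We do not treat algebras which are not primitive. The commutative example shows that some restriction is needed there.

\section{Proof of the main theorem} \label{section2}

We fix $A$, $B$, $G_A$, $G_B$ and $\Phi$ as in Theorem \ref{theorem1}, and call its two parts the \emph{linear case} and the \emph{unitary case}. Both algebras are prime and have centre $\CC$. We let $B$ act faithfully and irreducibly on a Hilbert space $\calH$, which is infinite-dimensional. We write $(g,h)=ghg^{-1}h^{-1}$ and $[x,y]=xy-yx$.

Let $\fa$ and $\fb$ denote $A$ and $B$ in the linear case, and their skew-adjoint parts in the unitary case. Being open, $G_A$ and $G_B$ contain the identity components, and in particular the exponentials of $\fa$ and $\fb$. Hence both groups have centre $Z=\CC^\times$ in the linear case and $Z=\TT$ in the unitary case. So $\Phi$ induces an isomorphism
\[ \bar\Phi\colon G_A/Z\to G_B/Z . \]

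For $g\in G_B$, let $\sigma(g)$ be the inner automorphism of $A$ given by any element of the coset $\bar\Phi^{-1}(gZ)$. Then $\sigma$ is a representation of $G_B$ on the Banach space $A$, with kernel $Z$. Put
\[ L(g)=\max\{\|\sigma(g)\|,\|\sigma(g)^{-1}\|\}, \qquad \nu(g)=\|\sigma(g)-1\| . \]
Most of our work goes into the following statement.
\begin{itemize}
\item[$(*)$] \emph{For every $\epsilon>0$ there is $\delta>0$ such that $\nu(v)\geq\delta$ whenever $v\in G_B$, $\|v\|=1$ and $\dist(v,\CC)\geq\epsilon$.}
\end{itemize}

Call a subset of $G_B$ \emph{tame} if $L$ is bounded on it. Since $L(gh)\leq L(g)L(h)$ and $L(g^{-1})=L(g)$, products and commutators of elements of two tame sets again form tame sets. For invertible operators we have $(S,T)-1=[S-1,T-1]S^{-1}T^{-1}$, and therefore
\begin{equation} \label{equation1}
\nu((g,h))\leq 2L(g)L(h)\,\nu(g)\nu(h).
\end{equation}
As $\nu\leq 2L$, for each tame set there is a constant $C$ such that
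\begin{equation} \label{equation2}
\nu((g,h))\leq C\min\{\nu(g),\nu(h)\}
\end{equation}
for all $g$ and $h$ in the set.

We consider the linear case first. If $X\in B$ and $X^2=0$, then $1+X=e^X\in G_B$. Multiplying out, one finds that
\begin{equation} \label{equation3}
(1+X,1+Y)=1+XY \qquad\text{if } X^2=Y^2=YX=0 .
\end{equation}

We need a substitute for matrix units. It consists of a $C^*$-algebra $M$ of operators on $\calH$ containing $B$, contractions $e_1,\ldots,e_7,h,p\in M$, and pairwise orthogonal positive contractions $b_1,b_2,\ldots\in B$, such that
\begin{enumerate}
\item [(a)] $e_i^*e_j=\delta_{ij}h$;
\item [(b)] $pe_i=e_i$ for $i=4,5$, and $pe_i=0$ for the other $i$;
\item [(c)] $hb_n=b_n$ and $Mb_nM\subset B$, and $b_n$ acts as a unit on some non-zero positive element of $B$.
\end{enumerate}

If $B$ contains the compact operators, let $M$ consist of all bounded operators. Take isometries $e_i$ with orthogonal ranges, put $h=1$ and $p=e_4e_4^*+e_5e_5^*$, and take orthogonal projections $b_n$ of rank one.

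Otherwise $B$ contains no non-zero compact operator, and we put $M=B$. An infinite-dimensional $C^*$-algebra has a self-adjoint element with infinite spectrum. Functional calculus therefore gives pairwise orthogonal non-zero positive $a_1,\ldots,a_7\in B$ and a positive contraction $p$, with $pa_i=a_i$ for $i=4,5$ and $pa_i=0$ otherwise. Start with $e_1=a_1$. Suppose that $e_i\in\overline{a_iB}$, $i\leq k$, have a common modulus $m\neq0$, and let $e_i=u_im$ be their polar decompositions. By primeness there is a non-zero $e_{k+1}\in a_{k+1}Bm$. Since $|e_{k+1}|\in\overline{mB}$, the element $u_i|e_{k+1}|$ lies in $\overline{a_iB}$ and has modulus $|e_{k+1}|$, and we replace $e_i$ by it. When all seven elements have a common modulus $m$, we multiply them on the right by $f(m)$, where $f(t)=\min\{1/t,2/\|m\|\}$. Now (a) and (b) hold, and the hereditary subalgebra $\{a\in B \mid ha=ah=a\}$ is non-zero. This subalgebra is infinite-dimensional, since a minimal projection in it would have rank one. Functional calculus in it provides the $b_n$.

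The first lemma is our version of the summation argument from \cite{MS}.

\begin{lemma} \label{lemma3}
There is $b\in\{b_1,b_2,\ldots\}$ with the following property. Let $D=\{a\in B\mid ba=ab=a\}$. Then, for every $\rho>0$, the elements
\[ 1+e_iar, \qquad i\in\{1,2,3\},\ a\in D,\ r\in M,\ re_ia=0,\ \|a\|,\|r\|\leq\rho, \]
form a tame set.
\end{lemma}

\begin{proof}
Let $R=\{r\in M\mid re_4=re_5=0\}$. Given $r_n\in R$ with $\|r_n\|\leq2^{-n}$, put
\[ Y=\sum_n e_4b_nr_n\in B, \qquad X_n=e_5b_ne_4^* . \]
Then $X_n^2=Y^2=YX_n=0$ and $X_nY=e_5b_n^2r_n$. So (\ref{equation3}) gives
\begin{equation} \label{equation4}
L(1+e_5b_n^2r_n)\leq L(1+X_n)^2\,L(1+Y)^2
\end{equation}
for all $n$. Suppose that, for infinitely many $n$, the set
\[ \{1+e_5b_n^2r \mid r\in R,\ \|r\|\leq2^{-n}\} \]
is not tame. For these $n$ choose $r_n$ so that the left side of (\ref{equation4}) exceeds $nL(1+X_n)^2$, and put $r_n=0$ for the other $n$. Then $L(1+Y)^2>n$ for infinitely many $n$, which is absurd. So the set is tame for all large $n$. The map $r\mapsto 1+e_5b_n^2r$ is a homomorphism on the additive group $R$, and hence it then takes every bounded subset of $R$ to a tame set.

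The same argument applies to $R'=\{r\in M\mid re_6=re_7=0\}$ and the map $r\mapsto1+e_7b_n^2r$. Fix an $n$ which works for both maps, and put $b=b_n$.

Let $i\in\{1,2,3\}$, $a\in D$ and $\|a\|\leq\rho$. Since $ae_5^*\in R'$, the identity
\[ 1+e_iae_5^*=(1+e_ibe_7^*,\;1+e_7b^2ae_5^*) \]
shows that the elements on the left form a tame set. By symmetry, so do the elements $1+e_iae_7^*$. Now let $re_ia=0$ and $\|r\|\leq\rho$, and put $r'=r-rp$ and $r''=rp$. By (b) we have $r'\in R$, $r''\in R'$ and $r'e_ia=r''e_ia=0$. Therefore
\[ 1+e_iar=(1+e_iar')(1+e_iar''), \]
and by (\ref{equation3}) the two factors are equal to
\[ (1+e_iae_5^*,\;1+e_5b^2r') \qquad\text{and}\qquad (1+e_iae_7^*,\;1+e_7b^2r''). \]
Their entries range over tame sets.
\end{proof}

By (c), $D$ is a non-zero $C^*$-subalgebra of $B$, we have $DMD\subset D$, and $h$ acts as a unit on $D$. For $a\in D$ and distinct $i,j\in\{1,2,3\}$ put
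\[ t_{ij}(a)=1+e_iae_j^* . \]
These elements form a tame set when $a$ stays bounded. By (\ref{equation3}) we have $(t_{ij}(a),t_{jk}(a'))=t_{ik}(aa')$ for distinct $i,j,k$.

We shall use the following observation twice. If $m\in D$ and $\|m\|\geq\gamma>0$, then there are $a,d\in D$ with
\begin{equation} \label{equation5}
dma=a, \qquad \|a\|=1, \qquad \|ma^3\|=\|m\|, \qquad \|d\|\leq 2/\gamma .
\end{equation}
Indeed, let $f\colon[0,\infty)\to[0,1]$ be continuous, equal to $0$ on $[0,\gamma^2/4]$ and to $1$ on $[\gamma^2,\infty)$, and let $k(t)=\min\{1/t,4/\gamma^2\}$. Then $a=f(m^*m)$ and $d=k(m^*m)m^*$ will do.

\begin{lemma} \label{lemma4}
For every $\gamma>0$ there is $\delta>0$ such that $\nu(t_{12}(m))\geq\delta$ for all $m\in D$ with $\gamma\leq\|m\|\leq1$.
\end{lemma}

\begin{proof}
Choose $a$ and $d$ as in (\ref{equation5}). Then
\[ t_{13}(ma)=(t_{12}(m),t_{23}(a)), \qquad t_{23}(a)=(t_{21}(d),t_{13}(ma)). \]
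All the entries lie in a tame set which depends only on $\gamma$. Apply (\ref{equation2}) to the second identity and (\ref{equation1}) to the first. This gives
\[ \nu(t_{23}(a))\leq C\,\nu(t_{12}(m))\,\nu(t_{23}(a)), \]
where $C$ depends only on $\gamma$. The element $t_{23}(a)$ is not a scalar, so $\nu(t_{23}(a))\neq0$, and we may take $\delta=1/C$.
\end{proof}

Next we conjugate an element which is far from the scalars until one of its off-diagonal entries is large. By functional calculus in $D$, we can fix a positive contraction $c\in D$ and a unit vector $\zeta\in\calH$ with $c\zeta=\zeta$. The vectors $e_1\zeta$ and $e_2\zeta$ are then orthonormal.

\begin{lemma} \label{lemma5}
There is a constant $K$ with the following property. If $v\in G_B$, $\|v\|=1$ and $\dist(v,\CC)\geq\epsilon>0$, then there is $u\in G_B$ with $L(u)\leq K$ such that $w=uvu^{-1}$ satisfies
\[ \|w\|\leq2, \qquad \|ce_2^*we_1c\|\geq\epsilon/10 . \]
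\end{lemma}

\begin{proof}
By Baire's theorem, some set $\{L\leq k\}$ is dense in a non-empty open subset of $G_B$. Then $\{L\leq k^2\}$ is dense in a neighbourhood of $1$. There is $n$ such that this neighbourhood contains $e^{ix/n}$ for all $x\in B$ with $\|x\|\leq\pi$. Put $K=k^{2n}$. Then every such $e^{ix}$ lies in the closure of $\{L\leq K\}$.

Let $\beta$ be the supremum of $|\langle v\xi,\eta\rangle|$ over all orthonormal pairs $\xi,\eta$. Testing on the pair $(\xi\pm\eta)/\sqrt2$, we see that $|\langle v\xi,\xi\rangle-\langle v\eta,\eta\rangle|\leq4\beta$ for orthonormal $\xi,\eta$. Any two unit vectors are orthogonal to a third one, so the numerical range of $v$ has diameter at most $8\beta$. Moreover $\|v\xi-\langle v\xi,\xi\rangle\xi\|\leq\beta$ for every unit vector $\xi$. It follows that $\dist(v,\CC)\leq9\beta$. Hence there is an orthonormal pair with $|\langle v\xi,\eta\rangle|>\epsilon/10$.

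Choose a self-adjoint operator $T$ on $\calH$ with $\|T\|\leq\pi$, $e^{iT}\xi=e_1\zeta$ and $e^{iT}\eta=e_2\zeta$. By Kaplansky's density theorem, $T$ is a strong limit of self-adjoint elements $x\in B$ with $\|x\|\leq\pi$. For one of them,
\[ |\langle e^{ix}ve^{-ix}e_1\zeta,e_2\zeta\rangle|>\epsilon/10 . \]
Any $u\in\{L\leq K\}$ close enough to $e^{ix}$ has the required properties.
\end{proof}

\begin{lemma} \label{lemma6}
Statement $(*)$ holds in the linear case.
\end{lemma}

\begin{proof}
Let $v$ be as in $(*)$, put $\gamma=\epsilon/10$, and take $w$ from Lemma \ref{lemma5}. Since $\nu(w)\leq K^2\nu(v)$, it suffices to bound $\nu(w)$ from below in terms of $\epsilon$. We may assume that $\nu(w)\leq1/2$, so that $L(w)\leq2$.

Apply (\ref{equation5}) to $m=ce_2^*we_1c\in D$. With the resulting $a$ and $d$, put
\[ x=e_1ca, \qquad r=dce_2^*, \qquad y=e_3^*-e_3^*we_1c\,r . \]
Then $\|r\|\leq2/\gamma$ and $\|y\|\leq1+4/\gamma$. From (a) and $dma=a$ we obtain
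\[ rx=0, \qquad rwx=a, \qquad yx=0, \qquad ywx=0, \qquad ye_3=h . \]
Hence the elements
\[ s=1+xyw, \qquad s'=1+xr \]
commute. By Lemma \ref{lemma3} they lie in a tame set which depends only on $\epsilon$.

We have $wsw^{-1}=1+wxy$. Since $s$ and $s'$ commute, (\ref{equation3}) gives
\[ (s',(w,s))=(s',wsw^{-1})=1+x(rwx)y=1+xay . \]
Another application of (\ref{equation3}) yields
\[ \big((s',(w,s)),\,t_{32}(a)\big)=1+xa(ye_3)ae_2^*=t_{12}(ca^3). \]
Using (\ref{equation2}) three times, we find that $\nu(t_{12}(ca^3))\leq C\nu(w)$, where $C$ depends only on $\epsilon$.

Finally, $ma^3=(ce_2^*we_1)\,ca^3$ and $\|ma^3\|\geq\gamma$. Therefore $\gamma/2\leq\|ca^3\|\leq1$, and Lemma \ref{lemma4} gives the required lower bound.
\end{proof}

In the unitary case every $\sigma(g)$ is an isometry, so tameness is automatic. On the other hand, there are no elementary matrices, and we use rotations instead.

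\begin{lemma} \label{lemma7}
Statement $(*)$ holds in the unitary case.
\end{lemma}

\begin{proof}
The function $\nu$ is now subadditive, symmetric and invariant under conjugation. We first observe that
\begin{equation} \label{equation6}
\nu(g)\geq1 \quad\text{if } gwg^{-1}=w^{-1} \text{ for some } w\in G_B \text{ with } w^2\notin Z .
\end{equation}
Indeed, the operator $Y=\sigma(w)-\sigma(w)^{-1}$ is non-zero and anticommutes with $\sigma(g)$. Thus $(\sigma(g)-1)Y+Y(\sigma(g)-1)=-2Y$, and (\ref{equation6}) follows by taking norms.

Let $v\in G_B$ and $\dist(v,\CC)\geq\epsilon$, where $0<\epsilon\leq1$. The spectrum of $v$ contains points $\lambda$ and $\mu$ with $|\lambda-\mu|\geq\epsilon$. Let $I$ and $J$ be the arcs of points within distance $\epsilon/8$ of $\lambda$ and of $\mu$. Choose continuous functions $f_1,f_2\geq0$ on $\TT$, supported in $I$ and $J$, with $f_1(\lambda)f_2(\mu)\neq0$. Let $E$ be the hereditary $C^*$-subalgebra generated by $f_1(v)+f_2(v)$. Put $s=\exp(i\pi k(v))\in G_B$, where $k$ is a real continuous function equal to $0$ on $I$ and to $1$ on $J$. Both $v$ and $s$ multiply $E$ into itself, and $s^2$ acts as a unit on $E$.

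Put $\tau=\kappa\epsilon$, where $\kappa>0$ is a small absolute constant. By primeness there is $z\in f_1(v)Bf_2(v)$ with $\|z\|=\tau$. Define
\[ u=(v,e^{z-z^*}), \qquad q=(u,s). \]
These elements lie in $1+E$, and $\nu(q)\leq4\nu(v)$. Since $s^2$ commutes with $u$, we have $sqs^{-1}=q^{-1}$.

Let $x=vzv^*-z$. From $\|vzv^*-\lambda\bar\mu z\|\leq\epsilon\tau/4$ we get $3\epsilon\tau/4\leq\|x\|\leq2\tau$. Also $x^2=0$ and $sxs^{-1}=-x$. Expanding, we obtain
\[ u=1+(x-x^*)+O(\tau^2), \qquad q=1+2(x-x^*)+O(\tau^2), \]
with absolute implied constants. So, for a suitable $\kappa$, the principal logarithm $\ell=\log q\in E$ is defined, and its norm $t_0$ satisfies $\epsilon\tau\leq t_0\leq1/2$. The element $\ell$ is skew-adjoint and anticommutes with $s$. Hence $y=\frac12(1+s)\ell$ satisfies
\[ y^2=0, \qquad \ell=y-y^*, \qquad \|y\|=t_0 . \]

By the universal property of the matrix cone \cite{Loring}, there is a $*$-homomorphism $j\colon C_0((0,t_0],M_2)\to B$ which sends the function $t\mapsto te_{12}$ to $y$. Extend it to the unitization. Since $\|y\|=t_0$, every function in its kernel vanishes at $t_0$. A continuous path $F\colon[0,t_0]\to\mathrm{SU}(2)$ with $F(0)=1$ is homotopic to the constant path, so $j(F)\in G_B$. Identify $\mathrm{SU}(2)$ with the unit quaternions, with $\mathbf{i}=ie_{11}-ie_{22}$ and $\mathbf{j}=e_{12}-e_{21}$. Then $q=j(Q)$, where $Q(t)=e^{t\mathbf{j}}$.

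Let $n$ be the integer part of $\pi/(2t_0)$. Then $\pi/4<nt\leq\pi/2$ on some interval $[t_1,t_0]$ with $0<t_1<t_0$. Choose a real continuous function $\alpha$ on $[0,t_0]$ with $\alpha(0)=0$ and $\cos2\alpha(t)=\cot^2nt$ on $[t_1,t_0]$, and put
\[ F=Q^n\,e^{\alpha\mathbf{i}}\,Q^n\,e^{-\alpha\mathbf{i}} . \]
On $[t_1,t_0]$ the real part of $F(t)$ is $\cos^2nt-\sin^2nt\cos2\alpha(t)=0$. Choose a continuous path $N$ of imaginary quaternions which vanishes on $[0,t_1]$, is everywhere orthogonal to $F$, and has $|N(t_0)|=1$. Then $FNF^{-1}=-N$, so $j(F)$ conjugates $w=j(e^N)$ to its inverse. Since $e^{2N(t_0)}$ is not a scalar matrix, $w^2\notin Z$. Now (\ref{equation6}) gives
\[ 1\leq\nu(j(F))\leq2n\,\nu(q)\leq8n\,\nu(v). \]
As $n\leq\pi/(2\kappa\epsilon^2)$, this proves $(*)$.
\end{proof}

From now on the two cases are treated together. We use the Wintner--Wielandt theorem, which says that a commutator $[x,y]$ in a unital Banach algebra is never a non-zero scalar.

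\begin{lemma} \label{lemma8}
There is a linear or conjugate-linear Lie algebra isomorphism $\theta\colon A/\CC\to B/\CC$ such that $\bar\Phi(e^xZ)=e^yZ$ whenever $x\in\fa$, $y\in\fb$ and $\theta(x+\CC)=y+\CC$. In the unitary case $\theta$ is linear.
\end{lemma}

\begin{proof}
Let $g_n\to1$ in $G_A$, and choose $v_n\in\bar\Phi(g_nZ)$ of norm one. Then $\sigma(v_n)$ is conjugation by $g_n$, so $\nu(v_n)\to0$. By $(*)$ we have $\dist(v_n,\CC)\to0$, and thus $v_nZ\to Z$. So $\bar\Phi$ is continuous, and by symmetry so is its inverse.

The two quotients are real Banach--Lie groups, with Lie algebras $\fa/(\fa\cap\CC)$ and $\fb/(\fb\cap\CC)$. A continuous homomorphism between such groups is analytic \cite[Chapter III, \S8]{Bourbaki}. Its differential is therefore a real Lie algebra isomorphism $\theta$, compatible with the exponential maps. In the unitary case we complexify $\theta$, and the proof is complete.

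In the linear case, consider the linear and conjugate-linear parts
\[ \theta_1(x)=\tfrac12(\theta(x)-i\theta(ix)), \qquad \theta_2(x)=\tfrac12(\theta(x)+i\theta(ix)). \]
Expanding the bracket shows that $[\theta_1(x),\theta_2(y)]=0$ for all $x$ and $y$. Let $B_1,B_2\subset B$ be the preimages of the ranges of $\theta_1$ and $\theta_2$. Then $B_1+B_2=B$, and the two subspaces commute by the Wintner--Wielandt theorem. Since $B$ has centre $\CC$, each of them is the commutant of the other, and so is a subalgebra.

Take $x,x'\in B_1$ and $y,y'\in B_2$, and write $xy=x_1+y_1$ with $x_1\in B_1$ and $y_1\in B_2$. Then $[x,x']y=[x_1,x']$ lies in $B_1$, and so it commutes with $y'$. This means that $[x,x'][y,y']=0$. Using $B=B_1+B_2$ again, we get $[x,x']B[y,y']=0$. By primeness, one of $B_1$ and $B_2$ is commutative, hence central, hence equal to $\CC$. Thus $\theta_1=0$ or $\theta_2=0$.
\end{proof}

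The last ingredient is \cite[Theorem 2]{Bresar}, which for complex algebras reads as follows. \emph{Let $A$ and $B$ be centrally closed prime algebras, neither of which satisfies the standard polynomial identity of degree four. Let $\Theta\colon A\to B$ be a linear bijection with $[\Theta(x^2),\Theta(x)]=0$ for all $x$. Then there are a scalar $\omega\neq0$ and an isomorphism or anti-isomorphism $\psi\colon A\to B$ such that $\Theta-\omega\psi$ has central values.} Our algebras meet these hypotheses. Prime unital $C^*$-algebras are centrally closed \cite[Section 2.2]{AM}, and an algebra acting densely on an infinite-dimensional space satisfies no polynomial identity.

\begin{proof}[Proof of Theorem \ref{theorem1}]
If the map $\theta$ of Lemma \ref{lemma8} is conjugate-linear, we replace $A$ by its complex conjugate algebra, which has the same group of invertible elements. So we may assume that $\theta$ is linear.

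Lift $\theta$ to a unital linear bijection $\Theta\colon A\to B$. The commutator $[\Theta(x^2),\Theta(x)]$ is a scalar, and hence zero. Let $\omega$ and $\psi$ be given by Bre\v{s}ar's theorem. As an isomorphism or anti-isomorphism between $C^*$-algebras, $\psi$ is continuous.

Since $\theta$ preserves brackets, $(\omega\mp\omega^2)\psi([x,y])$ is a scalar for all $x,y\in A$, with the upper sign if $\psi$ is multiplicative. Taking $[x,y]\neq0$, we find that $\omega=1$ if $\psi$ is multiplicative and $\omega=-1$ otherwise. In both cases $\Psi(g)=\psi(g)^{\omega}$ defines a group isomorphism $\GL(A)\to\GL(B)$. By Lemma \ref{lemma8}, $\Phi(e^x)$ is a scalar multiple of $\Psi(e^x)=e^{\omega\psi(x)}$ for every $x\in\fa$.

Let $g\in G_A$ and put $b=\Psi(g)^{-1}\Phi(g)$. Take $x\in\fa$ and put $y=\omega\psi(x)$. Comparing the images of $ge^{tx}g^{-1}$ under $\Phi$ and $\Psi$, we see that $be^{ty}b^{-1}e^{-ty}$ is a scalar for all real $t$. Differentiation at $t=0$ shows that $byb^{-1}-y$ is a scalar. This scalar is zero, because $y$ and $byb^{-1}$ have the same spectrum. The elements $y$ span $B$, so $b$ is itself a scalar, which we denote by $\chi(g)$. Thus $\Phi=\chi\Psi$, and $\chi$ is a homomorphism. This proves (i).

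In the unitary case, let $u\in G_A$. Then $\Psi(u)$ is a scalar multiple of a unitary and has its spectrum in $\TT$, so it is unitary. Hence $\chi(u)\in\TT$ and $\psi(u^*)=\psi(u)^{-1}=\psi(u)^*$. Since $G_A$ spans $A$, the map $\psi$ preserves adjoints. If $\omega=1$, it is the required $*$-isomorphism. If $\omega=-1$, then $\Psi(u)=\psi(u)^*$, and $x\mapsto\psi(x)^*$ is the required conjugate-linear $*$-isomorphism.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corollary2}]
Every group is isomorphic to its opposite, so (iii) implies (i) and (ii). Conversely, either of (i) and (ii) provides a map $\psi$ as in Theorem \ref{theorem1}. Composing it with the involution if it is conjugate-linear, we obtain an algebra isomorphism of $A$ onto $B$ or onto its opposite. By Gardner's theorem \cite{Gardner}, two $C^*$-algebras which are isomorphic as algebras are $*$-isomorphic.
\end{proof}

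\end{document}
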